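\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{defns}[thm]{Definitions}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bP}{{\mathbf P}}
\newcommand{\bE}{{\mathbf E}}
\newcommand{\bR}{{\mathbf R}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\eps}{\epsilon}
\newcommand{\osc}{\operatorname{osc}}

\title[Return probabilities and alignment]{Return probabilities of random walks\\ and alignment of horospheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that simple random walk on a transient vertex-transitive graph with spectral radius $\rho$ is at its starting point at time $n$ with probability $O(\rho^n n^{-3/2})$. This settles a folklore conjecture, and the exponent is sharp. The same bound holds for every symmetric generating random walk on a non-amenable countable group, with no moment assumption, and for the heat kernel of every non-amenable regular cover of a closed manifold. We also prove Tang's conjecture that on a transient transitive graph the ratio of the first return probability to the return probability has a positive limit. The proofs treat level sets of positive superharmonic functions as horospheres and use a ground state estimate that resembles Furman's alignment property.
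\end{abstract}

\maketitle

\section{Introduction and Statement of the Main Results}

Let $\mu$ be a symmetric probability measure whose support generates a countable group $\Gamma$, and let $\rho=\limsup\mu^{*n}(e)^{1/n}$. Kesten \cite{Kesten} showed that $\rho<1$ exactly when $\Gamma$ is non-amenable. The basic general result on the subexponential correction is the following.

\begin{thm}[Guivarc'h, \cite{Guivarch}]\label{T:Guivarch}
If $\Gamma$ is non-amenable, then
\[
\sum_n\rho^{-n}\mu^{*n}(e)<\infty .
\]
\end{thm}

The even terms of this series decrease and dominate the odd ones, so $\mu^{*n}(e)=o(\rho^n/n)$. This is the best bound known to us that holds for all non-amenable groups. In the cases that have been computed the decay is faster. For finitely supported $\mu$ the correction is of order $n^{-3/2}$ on free groups (Lalley \cite{Lalley}), on surface groups (Gou\"ezel--Lalley \cite{GL}), on all non-elementary hyperbolic groups (Gou\"ezel \cite{Gouezel}), and for spectrally non-degenerate walks on relatively hyperbolic groups (Dussaule \cite{Dussaule}). Larger exponents occur on free products (Cartwright \cite{Cartwright}) and on semi-simple Lie groups (Bougerol \cite{Bougerol}). Each of these results depends on the particular geometry of the group.

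We fix some notation in order to state what has been expected in general.

\begin{defns}
All graphs are infinite, connected and locally finite. A graph is \emph{transitive} if its automorphism group has one orbit of vertices, and \emph{quasi-transitive} if it has finitely many. For simple random walk $(Y_n)$ and a base vertex $o$ we write
\[
u_n=\bP_o(Y_n=o),\qquad f_n=\bP_o(Y_n=o,\ Y_j\ne o\text{ for }0<j<n),
\]
with $f_0=0$. The \emph{spectral radius} is $\rho=\limsup u_n^{1/n}$.
\end{defns}

Two conjectures about transient transitive graphs are stated by Tang in \cite{Tang}, where the first is described as folklore:
\begin{itemize}
\item[(I)] $u_n=O(\rho^n n^{-3/2})$;
\item[(II)] $f_n$ and $u_n$ have the same order, and $f_n/u_n$ converges to an explicit positive constant.
\end{itemize}
For $\rho=1$ statement (I) is classical (Theorem~\ref{T:growth} below). Tang proved (I) for graphs with a closed, transitive, amenable, non-unimodular group of automorphisms. For graphs with a closed, transitive, non-unimodular group he proved that $f_n$ and $u_n$ agree up to a power of $n$. In that setting the modular function supplies a height function, and the height performs a random walk on $\bR$ to which ballot estimates apply. This mechanism already appears in the work of Varopoulos \cite{Varopoulos}. A general Cayley graph has no such height function.

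We prove both conjectures in full. The approach has a parallel in Furman's work \cite{Furman} on the space of horospheres of a negatively curved manifold, a principal $\bR$-bundle over the boundary. His \emph{alignment property} says that the only equivariant way to assign to a horosphere a probability measure on the boundary is to take the Dirac mass at its centre. It arises from a conflict: horospheres recur, while a horosphere together with a second boundary point escapes to infinity.

We replace Busemann functions by logarithms of positive $\rho$-superharmonic functions, which exist on every graph. They satisfy a quantitative form of alignment. It implies that the walk directed by such a function enters horoballs at a definite rate. On the other hand, homogeneity forces a definite proportion of loops to stay out of a horoball. Comparing these two facts gives the exponent $3/2$. We borrow the term ``alignment'' and the horospherical viewpoint from \cite{Furman}, but no theorem of that paper is needed.

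\subsection*{Random walks on graphs}

\begin{mthm}[{\bf Graphs: Return probabilities}]\label{T:graphs}
For every transient quasi-transitive graph there is a constant $C$ such that
\[
\bP_x(Y_n=y)\le C\rho^n n^{-3/2}
\]
for all vertices $x,y$ and all $n\ge1$.
\end{mthm}

Regular trees of degree at least three show that the exponent cannot be improved, and so does $\bZ^3$.

\begin{mthm}[{\bf Graphs: Bridges and first returns}]\label{T:first}
On every transient transitive graph the following hold.
\begin{enumerate}
\item For each $\alpha<3/2$ there is $C_\alpha$ such that, whenever $u_n>0$,
\[
\bP_o(Y_j=o\mid Y_n=o)=\frac{u_ju_{n-j}}{u_n}\le C_\alpha\, j^{-\alpha}\qquad(1\le j\le n/2).
\]
\item As $n\to\infty$ through the integers with $u_n>0$,
\[
\frac{f_n}{u_n}\longrightarrow\Big(\sum_{j\ge0}\rho^{-j}u_j\Big)^{-2}>0 .
\]
\end{enumerate}
\end{mthm}

\subsection*{General cocompact walks}

The proof of Theorem~\ref{T:graphs} uses neither discreteness nor bounded steps. Its natural setting is as follows.

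\begin{defn}\label{D:walk}
A \emph{cocompact symmetric walk} consists of a locally compact second countable space $X$, a Radon measure $m$ on $X$, a bounded Borel function $p:X\times X\to[0,\infty)$ and a group $G$ of homeomorphisms of $X$, subject to three conditions. Here $p_n$ is the $n$-th iterate of the kernel $p$ with respect to $m$.
\begin{itemize}
\item[(W1)] $p(x,y)=p(y,x)$ and $\int p(x,z)\,dm(z)=1$ for all $x,y$.
\item[(W2)] $G$ preserves $m$ and $p$, and $GK=X$ for some compact set $K$.
\item[(W3)] For each compact $K\subset X$ there are $C$ and $\ell$ with
\[
p(x,z)\le C\sum_{j=1}^{\ell}p_j(y,z)\qquad(x,y\in K,\ z\in X).
\]
\end{itemize}
Its \emph{spectral radius} $\rho\in(0,1]$ is the norm on $L^2(m)$ of the operator $P$ with kernel $p$.
\end{defn}

When $X$ is discrete and $m$ has full support, (W3) follows from irreducibility.

\begin{mthm}[{\bf General case: Return probabilities}]\label{T:general}
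For every cocompact symmetric walk with $\rho<1$ there is a constant $C$ such that
\[
p_n(x,y)\le C\rho^n n^{-3/2}\qquad(x,y\in X,\ n\ge1).
\]
\end{mthm}

\begin{cor}\label{C:main}
In each of the following cases the stated bound holds for some constant $C$.
\begin{enumerate}
\item Let $\mu$ be a symmetric generating probability measure on a non-amenable countable group. Then $\mu^{*n}(g)\le C\rho^nn^{-3/2}$ for all $g$ and all $n\ge1$.
\item Let $G$ be a locally compact second countable group which is non-amenable or non-unimodular. Let $\mu$ be a symmetric probability measure with density $\phi\in C_c(G)$ relative to left Haar measure, such that $\{\phi>0\}$ generates $G$. Then $\phi^{*n}(e)\le C\|\lambda_G(\mu)\|^nn^{-3/2}$, where $\lambda_G$ is the regular representation.
\item Let $M$ be a complete connected Riemannian manifold with cocompact isometry group, whose Laplacian has bottom of spectrum $\lambda_0>0$. Then its heat kernel satisfies
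\[
k_t(x,y)\le Ct^{-3/2}e^{-\lambda_0t}\qquad(x,y\in M,\ t\ge1).
\]
\end{enumerate}
\end{cor}

By Brooks' theorem \cite{Brooks}, item (3) applies to every regular cover of a closed manifold with non-amenable deck group. Ledrappier and Lim \cite{LL} proved an asymptotic of this order for universal covers of closed negatively curved manifolds. So the bound is sharp here too, but it needs no assumption on curvature.

\begin{rem}
The invariance of $m$ in (W2) matters. A biased nearest neighbour walk on $\bZ$ is reversible, translation invariant and has $\rho<1$, yet $u_{2n}\asymp\rho^{2n}n^{-1/2}$. We make no claim about non-symmetric walks.
\end{rem}

\subsection*{Organization of the paper}
Section~\ref{S:prelim} introduces horofunctions and collects elementary estimates. Section~\ref{S:align} establishes alignment, and Section~\ref{S:rec} derives from it the rate of recurrence to horoballs. Section~\ref{S:loops} bounds the weight of loops in terms of that rate. Section~\ref{S:bridges} contains a finite time version of the argument, which is needed for bridges. The results above are deduced in Section~\ref{S:proofs}.

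\section{Preliminaries}\label{S:prelim}

\subsection{Growth of graphs}
We quote the following theorem, which combines results of Gromov, Trofimov, Varopoulos and Saloff-Coste. See \cite[\S5 and \S14]{Woess}, and also \cite{TT} for the dichotomy in (1). We write $B(R)$ for the ball of radius $R$ about $o$.

\begin{thm}\label{T:growth}
For a quasi-transitive graph the following hold.
\begin{enumerate}
\item Either $|B(R)|\asymp R^D$ for an integer $D$, or $R^{-D}|B(R)|\to\infty$ for every $D$. In the first case the graph is transient if and only if $D\ge3$.
\item If $|B(R)|\ge cR^3$ for some $c>0$ and all $R$, then $\bP_x(Y_n=y)\le Cn^{-3/2}$ for some $C$ and all $x,y,n$.
\end{enumerate}
\end{thm}

\subsection{Green functions}
From here to the end of Section~\ref{S:loops} we fix a cocompact symmetric walk with $\rho<1$. We also fix a compact set $K_0$ with $GK_0=X$ and $m(K_0)>0$, and a point $o\in K_0$. Norms of functions are taken in $L^2(m)$. Put
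\[
T=P/\rho,\qquad t_n=p_n/\rho^n,\qquad t=t_1 .
\]
The operator $T$ is self-adjoint of norm one. It also acts pointwise on non-negative Borel functions. We have $\|t(x,\cdot)\|^2\le\rho^{-2}\sup p$, and
\begin{equation}\label{e:inner}
t_{n+1}(x,\cdot)=T^nt(x,\cdot),\qquad t_{i+j}(x,y)=\langle t_i(x,\cdot),t_j(y,\cdot)\rangle .
\end{equation}
Hence the kernels $t_n$ are uniformly bounded, and $t_{2n}(x,x)$ is non-increasing in $n$. For $1/2\le r<1$ define
\begin{gather*}
U_r(x,y)=\sum_{n\ge1}r^nt_n(x,y),\qquad \omega(r)=1+U_r(o,o),\\
b_x(r)=\|U_r(x,\cdot)\|^2=\sum_{n\ge2}(n-1)r^nt_n(x,x),\qquad b(r)=\sup_xb_x(r)<\infty .
\end{gather*}
The square norm of the Green function is also the central quantity in \cite{GL} and \cite{Gouezel}. Our aim is the bound $b(r)\le C(1-r)^{-1/2}$.

\begin{lem}[Harnack inequality]\label{L:Harnack}
For each compact $K$ there is $C_K\ge1$, independent of $r$, such that
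\[
U_r(x,z)\le C_KU_r(y,z)\qquad(g\in G,\ x,y\in gK,\ z\in X).
\]
\end{lem}

\begin{proof}
By invariance we may take $g$ trivial. Composing (W3) with $P^{n-1}$ gives
\begin{equation}\label{e:W3n}
p_n(x,z)\le C\sum_{j=0}^{\ell-1}p_{n+j}(y,z)\qquad(x,y\in K,\ n\ge1).
\end{equation}
Multiply by $(r/\rho)^n$, sum over $n$, and use $\rho/r\le2$.
\end{proof}

\subsection{Horofunctions}

\begin{defn}
A \emph{horofunction} is a Borel function $h:X\to(0,\infty)$ such that $Th\le h$ and, for each compact $K$, the ratios $h(x)/h(y)$ with $x,y\in gK$ and $g\in G$ are bounded. Its \emph{height} is $S=\log h$. The sets $\{h\ge c\}$ are its \emph{horoballs}.
\end{defn}

\begin{exmp}
On the $(q+1)$-regular tree, let $\beta$ be a Busemann function increasing towards an end. Then $q^{\beta/2}$ is a horofunction, and its horoballs are the usual ones.
\end{exmp}

\begin{lem}\label{L:exists}
Horofunctions exist.
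\end{lem}

\begin{proof}
We have $U_r(o,o)\ge r^2t_2(o,o)>0$. The functions $h_r=U_r(\cdot,o)/U_r(o,o)$ satisfy $h_r(o)=1$, $Th_r\le h_r/r$, and the inequalities of Lemma~\ref{L:Harnack}. Let $h$ be their lower limit along a sequence $r\to1$. These inequalities pass to $h$, so $h$ is positive and finite everywhere. Fatou's lemma gives $Th\le h$.
\end{proof}

Fix a horofunction $h$. Enlarge the constants $C_K$ so that also $h(x)\le C_Kh(y)$ for $x,y\in gK$, and put $\kappa=C_{K_0}$. Since $b_x(r)$ is $G$-invariant in $x$, Lemma~\ref{L:Harnack} gives
\begin{equation}\label{e:homog}
b(r)\le\kappa^2\,b_x(r)\qquad(x\in X).
\end{equation}

The \emph{$h$-walk} is the Doob transform, with sub-Markov kernel
\[
P^h(x,dy)=t(x,y)\frac{h(y)}{h(x)}\,dm(y).
\]
Its law from $x$ is denoted by $\bP^h_x$. An event that involves $Y_n$ is understood to include survival up to time $n$.

\begin{lem}[Domination]\label{L:dom}
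There is a constant $C$ such that
\[
U_r(x,y)\le C\,\omega(r)\frac{h(y)}{h(x)}\qquad(x,y\in X,\ 1/2\le r<1).
\]
\end{lem}

\begin{proof}
Choose a translate $D=gK_0$ containing $x$, and let $V=\sum_{n\ge0}(rT)^n1_D$. By Lemma~\ref{L:Harnack} and symmetry, $U_r(x,\cdot)\le\kappa\, m(K_0)^{-1}V$. For the same reasons, on $D$ we have
\[
V\le L:=1+\kappa^2m(K_0)U_r(o,o).
\]
The function $H=\kappa Lh/h(x)$ satisfies $TH\le H$, and $H\ge L$ on $D$. The partial sums of $V$ satisfy $V_{n+1}=1_D+rTV_n$. If $V_n\le H$, then $V_{n+1}\le rTH\le H$ outside $D$, and $V_{n+1}\le L\le H$ on $D$. By induction $V\le H$.
\end{proof}

The next lemma is where the assumption $\rho<1$ enters.

\begin{lem}[Descent]\label{L:descent}
For every $a>0$ there are $k\ge1$ and $c>0$ such that
\[
\bP^h_x\big(S(Y_k)\le S(x)-a\big)\ge c\qquad(x\in X).
\]
\end{lem}

\begin{proof}
Choose $k$ with $2\rho^k\le e^{-a}$. Since $P^kh\le\rho^kh$, the probability measure $p_k(x,\cdot)m$ gives mass at least $1/2$ to the set $\{h\le2\rho^kh(x)\}$.

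By \eqref{e:W3n}, the densities $p_k(x,\cdot)$ with $x\in K_0$ have a common integrable majorant. So there is a compact $K\supset K_0$ to which each of them gives mass at least $3/4$.

For $x\in gK_0$, the set $gK\cap\{h\le2\rho^kh(x)\}$ therefore has mass at least $1/4$ for $p_k(x,\cdot)m$. On this set $h/h(x)\ge1/C_K$, so we may take $c=1/(4C_K)$.
\end{proof}

\section{Horofunctions and the Alignment Property}\label{S:align}

In our setting alignment rests on the following consequence of symmetry and convexity.

\begin{lem}[Alignment]\label{L:align}
Let $\iota$ be a measure preserving involution of a probability space. Let $v$ be a real measurable function with $v\circ\iota=-v$ and $\bE e^v\le1+\eps$, where $\eps\ge0$. Then
\[
\bE v^2\le2\eps,\qquad \bE|e^v-1|\le\eps+\sqrt{2\eps}.
\]
\end{lem}

\begin{proof}
We have $1+\frac12\bE v^2\le\bE\cosh v=\bE e^v$, which is the first bound. For the second, use $|e^v-1|\le(e^v-1-v)+|v|$ and $\bE v=0$.
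\end{proof}

The case $\eps=0$ gives alignment exactly as defined in \cite{Furman}. We record this to explain the name. Only the quantitative version, Theorem~\ref{T:align}, is used afterwards.

\begin{exmp}
Consider a symmetric generating measure $\mu$ on a countable group $\Gamma$. The horofunctions form a principal $\bR$-bundle over the space $B$ of those with $h(e)=1$. The group acts on $B$ by $(gh)(x)=h(g^{-1}x)/h(g^{-1})$. Suppose that $\nu$ is a probability measure on $B$, carried by solutions of $Th=h$, with
\[
\frac{dg_*\nu}{d\nu}(h)=h(g)^2\qquad(g\in\Gamma).
\]
For simple random walk on a free group, the Patterson--Sullivan measure is an example. Then $h\mapsto\delta_h$ is the only equivariant measurable map $h\mapsto\eta_h$ from $(B,\nu)$ to probability measures on $B$.

Indeed, the probability measure $\rho^{-1}\mu(s)h(s)\,d\eta_h(h')\,d\nu(h)$ is invariant under
\[
(s,h,h')\mapsto(s^{-1},s^{-1}h,s^{-1}h').
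\]
The function $v=\log(h'(s)/h(s))$ changes sign under this involution, and $\bE e^v\le1$. So almost surely $h'=h$ on the support of $\mu$. By equivariance the same holds for all translates of $(h,h')$, and hence $h'=h$.
\end{exmp}

For small $\eps$, the lemma says that a positive $L^2$ function which is close to the top of the spectrum has nearly the same local ratios as $h$. The computation is a form of the classical ground state transform. We use it to replace the $h$-walk by a stationary process. Norms of measures are total variation norms.

\begin{thm}[Quantitative alignment]\label{T:align}
Let $\sigma=1+2/\sqrt\rho$. For every $\delta>0$ there is a stationary reversible Markov chain $(Y_n)$ on $X$, with initial probability distribution $\pi$ and law $\bP$, such that
\begin{enumerate}
\item $\bE\,(S(Y_1)-S(Y_0))^2\le\sigma^2$;
\item for every $n$ and every event $E$ determined by $Y_0,\dots,Y_n$,
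\[
\int\bP^h_x(E)\,d\pi(x)\le\bP(E)+n\delta .
\]
\end{enumerate}
\end{thm}

\begin{proof}
The operator $T$ is self-adjoint, preserves positivity and has norm one. So there are Borel functions $\xi:X\to(0,\infty)$ with $\|\xi\|=1$ and $\langle T\xi,\xi\rangle=1/(1+\eps)$, where $\eps\in[0,1/2]$ is as small as we wish. The measure
\[
(1+\eps)\,\xi(x)t(x,y)\xi(y)\,dm(x)\,dm(y)
\]
is a symmetric probability measure on $X\times X$. Write it as $\pi\otimes Q$, where $\pi$ is its marginal and $Q(x,dy)=t(x,y)\xi(y)\,dm(y)/T\xi(x)$. This defines the chain.

The functions
\[
w(x,y)=\log\frac{\xi(x)}{\xi(y)},\qquad v(x,y)=S(y)-S(x)+w(x,y)
\]
are antisymmetric. With $\pi'=(1+\eps)\xi^2m$ we have
\[
e^v\cdot(\pi\otimes Q)=\pi'\otimes P^h,
\]
and the right side has mass at most $1+\eps$. Lemma~\ref{L:align} gives $\bE v^2\le1$ and
\[
\|\pi\otimes Q-\pi'\otimes P^h\|\le\eps':=\eps+\sqrt{2\eps}.
\]
By (W1), $\bE e^w=(1+\eps)/\rho\le2/\rho$. The same lemma then gives $\bE w^2\le4/\rho$, and (1) follows.

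The first marginal of $\pi'\otimes P^h$ is at most $\pi'$, so $\|(\pi-\pi')^+\|\le\eps'$. Comparing total masses, we get $\|\pi-\pi'\|\le2\eps'+\eps\le3\eps'$. Hence
\[
\|\pi\otimes Q-\pi\otimes P^h\|\le4\eps',
\]
and we choose $\xi$ so that $4\eps'\le\delta$.

For $0\le j\le n$, consider the measure on paths that starts from $\pi$, makes $j$ steps with $Q$, and then makes $n-j$ steps with $P^h$. Since $\pi Q=\pi$ and $P^h$ is sub-Markov, consecutive measures in this list differ by at most $\delta$. This proves (2).
\end{proof}

\section{Recurrence to Horoballs}\label{S:rec}

The first half of the next proof is the forward and backward martingale decomposition of Lyons and Zheng \cite{LZ}. See \cite{NPSS} for its use in discrete time.

\begin{lem}[Long descents are rare]\label{L:records}
Let $(Y_j)$ be a stationary reversible Markov chain and $S$ a measurable real function on its state space. Put $S_j=S(Y_j)$ and assume that $\bE(S_1-S_0)^2\le\sigma^2$. Then for $\eta>0$, $k\ge1$ and $n\ge0$,
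\[
\bP\big(S_j\le S_0-\eta\ \text{ for all }k\le j\le k+n\big)\le\frac{k(1+5\sigma/\eta)}{\sqrt{n+1}} .
\]
\end{lem}

\begin{proof}
Let $\beta(x)=\bE(S_1-S_0\mid Y_0=x)$. For $0\le j\le n$ put
\[
M_j=\sum_{i=0}^{j-1}\big(S_{i+1}-S_i-\beta(Y_i)\big),\qquad
M'_j=\sum_{i=n-j}^{n-1}\big(S_i-S_{i+1}-\beta(Y_{i+1})\big).
\]
The first sequence is a martingale. By reversibility the second is a martingale for the reversed filtration. The increments of both have second moment at most $\sigma^2$, and $\bE\beta(Y_j)^2\le\sigma^2$. Moreover
\[
2(S_j-S_0)=M_j+M'_{n-j}-M'_n-\beta(Y_j)+\beta(Y_0).
\]
Let $\osc=\max_{j\le n}S_j-\min_{j\le n}S_j$. Then
\[
\osc\le\max_j|M_j|+\max_j|M'_j|+\max_j|\beta(Y_j)| .
\]
Apply Doob's inequality to the first two terms, and bound the third by $(\sum_j\beta(Y_j)^2)^{1/2}$. This gives $\bE\osc\le5\sigma\sqrt{n+1}$.

Let $I$ be the set of $i\in\{0,\dots,n\}$ such that $S_{i+j}\le S_i-\eta$ for all $k\le j\le k+n$. It has a subset of at least $|I|/k$ elements which are pairwise at least $k$ apart. Along this subset the height drops by at least $\eta$ from each element to the next. Hence $|I|\le k(1+\osc/\eta)$. By stationarity, the probability in the statement equals $\bE|I|/(n+1)$.
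\end{proof}

For $\Lambda>1$ and $x\in X$ consider the horoball
\[
A_x=\{y\in X:h(y)\ge\Lambda h(x)\}.
\]
The discounted time that the $h$-walk spends before entering it is
\[
\tau_r(x)=\sum_{n\ge0}r^n\,\bP^h_x(Y_0,\dots,Y_n\notin A_x).
\]

\begin{thm}[Rate of recurrence]\label{T:rec}
For every $\Lambda>1$ there is a constant $C$ such that
\[
\inf_{x\in X}\tau_r(x)\le\frac{C}{\sqrt{1-r}}\qquad(1/2\le r<1).
\]
\end{thm}

\begin{proof}
Take $k$ and $c$ from Lemma~\ref{L:descent} with $a=1+\log\Lambda$. Let $E_n$ be the event that $S(Y_j)\le S(Y_0)-1$ for all $k\le j\le k+n$. It occurs if $S(Y_k)\le S(Y_0)-a$ and the next $n$ steps avoid $A_{Y_k}$. By the Markov property,
\[
c\,\inf_y\tau_r(y)\le\sum_{n\ge0}r^n\,\bP^h_x(E_n)\qquad(x\in X).
\]
Integrate against the measure $\pi$ of Theorem~\ref{T:align} and apply Lemma~\ref{L:records}:
\[
c\,\inf_y\tau_r(y)\le\sum_{n\ge0}r^n\Big(\frac{k(1+5\sigma)}{\sqrt{n+1}}+(n+k)\delta\Big).
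\]
The constants $k,c,\sigma$ do not depend on $\delta$ or $r$. Let $\delta\to0$ with $r$ fixed, and use $\sum_nr^n(n+1)^{-1/2}\le2(1-r)^{-1/2}$.
\end{proof}

\section{Loops outside a Horoball}\label{S:loops}

We now show that paths which avoid a horoball carry a fixed share of the norm of the Green function. This bounds the time $\tau_r(x)$ from below at every point.

\begin{thm}[Escape]\label{T:escape}
Let $\Lambda=2\kappa$. There is a constant $C$ such that
\[
b(r)\le C\,\omega(r)\,\tau_r(x)\qquad(x\in X,\ 1/2\le r<1).
\]
\end{thm}

\begin{proof}
Fix $x$ and write $A=A_x$. Let $t_n^A(x,y)$ be the part of the integral defining $t_n(x,y)$ in which all $n-1$ intermediate points lie outside $A$. Put
\[
W(y)=\sum_{n\ge1}r^nt^A_n(x,y)\le U_r(x,y).
\]
Splitting a path at its first intermediate point in $A$ gives
\begin{equation}\label{e:split}
U_r(x,\cdot)=W+\int_AW(z)\,U_r(z,\cdot)\,dm(z).
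\end{equation}
The quantity $h(x)^{-1}\int_At_n^A(x,z)h(z)\,dm(z)$ is the probability that the $h$-walk from $x$ first enters $A$ at time $n$. These probabilities sum to at most one, and $h\ge2\kappa h(x)$ on $A$. Therefore
\[
\int_AW\,dm\le\frac1{2\kappa}.
\]
Apply Minkowski's inequality to \eqref{e:split}, and then \eqref{e:homog}:
\[
\|W\|\ge\sqrt{b_x(r)}-\frac{\sqrt{b(r)}}{2\kappa}\ge\frac{\sqrt{b(r)}}{2\kappa}.
\]
In the other direction, Lemma~\ref{L:dom} gives
\begin{align*}
\|W\|^2&\le C\omega(r)\int W(y)\frac{h(y)}{h(x)}\,dm(y)\\
&\le C\omega(r)\sum_{n\ge1}r^n\,\bP^h_x(Y_0,\dots,Y_{n-1}\notin A)\le C\omega(r)\tau_r(x).\qedhere
\end{align*}
\end{proof}

\section{Horoballs in Finite Time}\label{S:bridges}

Theorem~\ref{T:first} requires an upper bound for $u_{2n}^2/u_{4n}$. This does not follow from Theorem~\ref{T:graphs}, because there is no matching lower bound for the denominator. We therefore repeat the argument with $\rho$ replaced by the rate of decay observed at a given time.

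The notation of this section is independent of the previous ones. Let $X$ be a countably infinite set with counting measure and base point $o$. Let $P=(p(x,y))$ be an irreducible symmetric stochastic matrix, invariant under a transitive group. We assume that $P$ is positive semi-definite and that its non-zero entries are at least $1/d$. Call $x$ and $y$ \emph{neighbours} if $p(x,y)>0$. Each point has at most $d$ neighbours, and it is one of them.

By the spectral theorem, $u_n=p_n(o,o)$ is a positive, non-increasing, log-convex sequence. Put
\[
\rho_N=u_{N+1}/u_N,\qquad\gamma_N=1-\rho_N .
\]
For fixed $N$, the numbers $a_j=u_j/\rho_N^j$ satisfy
\begin{equation}\label{e:aj}
1=a_0\ge a_1\ge\dots\ge a_N=a_{N+1}\le a_{N+2}\le\cdots
\end{equation}

\begin{thm}[Finite time estimate]\label{T:finite}
There is a constant $C=C(d)$ such that for all $N\ge2$,
\[
\frac{u_N^2}{u_{2N}}\le\frac{u_N}{\rho_N^N}\le C\,\frac{(\log N)^2}{\gamma_N^3\,N^{3/2}} .
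\]
\end{thm}

\begin{proof}
The first inequality says that $a_N^2/a_{2N}\le a_N$, which follows from \eqref{e:aj}. For the second, write $\gamma=\gamma_N$. Since $a_N\le1$, we may assume that $N$ is large in terms of $d$ and that $\gamma\ge N^{-1/2}$. Set
\[
T=\frac P{\rho_N},\quad M=\Big\lfloor\frac N6\Big\rfloor,\quad r=1-\frac{100\log N}N,\quad s=\frac r{1+1/N},\quad\Theta=sT .
\]
Then $r^M\le N^{-14}$, $1-s\le101(\log N)/N$ and $\rho_N/s\le e^{-\gamma/2}$. The non-zero entries $\theta(x,y)$ of $\Theta$ are at least $1/(2d)$. The \emph{weight} of a path is the product of these entries along it.

Let $R_x=\sum_{0\le j<M}\Theta^j\delta_x$. By transitivity $b=\|R_x\|^2\ge1$ does not depend on $x$. By \eqref{e:aj},
\[
b=\sum_{i,j<M}s^{i+j}a_{i+j}\ge a_N\Big(\frac N{202\log N}\Big)^2 .
\]
So it suffices to prove that
\begin{equation}\label{e:goal}
b\le C\gamma^{-3}\sqrt N .
\end{equation}

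The role of the horofunction is played by a truncated Green function. Put
\[
h=\sum_{0\le j<M}(rT)^j\delta_o,\qquad\psi=\sum_{M\le j<3M}(rT)^j\delta_o,\qquad\Omega=\{h>N\psi\}.
\]
The set $\Omega$ is finite. For $j<3M$ we have $\|T^j\delta_o\|^2=a_{2j}\le1$. Hence $\|\psi\|\le N^{-13}$, while $\|h\|\ge1$. Also $(rT)^ih\le h+\psi$ for $0\le i\le2M$. It follows that
\begin{equation}\label{e:super}
\Theta h\le h\ \text{ on }\Omega,\qquad\Theta^ih\le(N+1)\psi\ \text{ outside }\Omega\quad(0\le i\le2M).
\end{equation}
In particular, $h(x)\le2d\,h(y)$ whenever $y\in\Omega$ and $x$ is a neighbour of $y$.

Define
\[
E(x)=\sum_{z\notin\Omega}\Big(\sum_{0\le i<2M}\Theta^i(x,z)\Big)^2,
\]
and call $x$ \emph{good} if $E(x)\le N^{-3}$. A good point and all its neighbours lie in $\Omega$. Let $\Omega_0$ be the set of points all of whose neighbours are good.

\begin{clm}\label{C:mass}
$\sum_{x\in\Omega_0}h(x)^2\ge\frac12\|h\|^2$.
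\end{clm}

A sum of squares of non-negative numbers is at most the square of their sum. So by symmetry and \eqref{e:super},
\[
\sum_xh(x)^2E(x)\le\sum_{z\notin\Omega}\Big(\sum_{i<2M}\Theta^ih(z)\Big)^2\le\big(2M(N+1)\|\psi\|\big)^2\le N^{-22}.
\]
Thus the points that are not good have $h^2$-mass at most $N^{-19}$. If a good point $x$ has a neighbour $y$ that is not good, then $y\in\Omega$, and so $h(x)\le2d\,h(y)$. Such points $x$ have $h^2$-mass at most $4d^3N^{-19}$. The claim follows.

\medskip

For $z\in\Omega_0$ we have $Ph(z)\le(\rho_N/s)h(z)$. So we can choose a neighbour $z'$ of $z$ with $h(z')\le e^{-\gamma/2}h(z)$. The horoball
\[
A(z)=\{y\in\Omega:h(y)\ge e^{\gamma/4}h(z')\}
\]
contains $z$ but not $z'$. Let $L_n(z)$ be the total weight of the loops of length $n$ at $z'$ which stay in $\Omega\setminus A(z)$.

\begin{clm}\label{C:avoid}
For $z\in\Omega_0$ we have $\sum_{n<2M}(n+1)L_n(z)\ge\gamma^2b/64$.
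\end{clm}

Let $R(y)$ be the total weight of the paths from $z'$ to $y$ of length less than $M$ which stay in $\Omega$. Define $W(y)$ in the same way with $\Omega\setminus A(z)$ in place of $\Omega$.

The number $b$ is the total weight of the pairs of paths from $z'$ that have lengths less than $M$ and a common endpoint. Such a pair forms a loop of length less than $2M$, and each loop comes from at most $M$ pairs. The loops of length less than $2M$ which leave $\Omega$ have total weight at most $E(z')$. Since $z'$ is good and $b\ge1$, we get
\[
\|R\|^2\ge b-ME(z')\ge(1-N^{-2})b .
\]

For $y\in A(z)$, let $F(y)$ be the total weight of the paths in $\Omega$ from $z'$ to $y$ which meet $A(z)$ only at their last step. By \eqref{e:super}, the kernel $\theta(x,y)h(y)/h(x)$ is sub-Markov on $\Omega$. Hence $\sum_yF(y)h(y)\le h(z')$, and so $\sum_yF(y)\le e^{-\gamma/4}$. Splitting paths at their first visit to $A(z)$ gives $R\le W+\sum_yF(y)R_y$. Therefore
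\[
\|W\|\ge(1-N^{-2}-e^{-\gamma/4})\sqrt b\ge\frac\gamma8\sqrt b .
\]
The claim follows, since $\|W\|^2\le\sum_{n<2M}(n+1)L_n(z)$.

\medskip

It remains to use recurrence. Here $h$ is square summable, so it can serve as the function $\xi$ in the proof of Theorem~\ref{T:align}, and the comparison of the two walks becomes a pointwise inequality. Let $(Y_n)$ be the stationary reversible chain on $\Omega$ with conductances $h(x)\theta(x,y)h(y)$. By \eqref{e:super}, its transition matrix satisfies
\[
Q(x,y)=\frac{\theta(x,y)h(y)}{\Theta(h1_\Omega)(x)}\ge\theta(x,y)\frac{h(y)}{h(x)} .
\]
So the probability of following a given loop in $\Omega$ is at least its weight, and $Q(x,y)\ge1/(4d^2)$ for neighbours in $\Omega$.

The stationary distribution $\pi$ is proportional to $h\cdot\Theta(h1_\Omega)$, which lies between $h^2/(2d)$ and $h^2$. By Claim~\ref{C:mass}, $\pi(\Omega_0)\ge1/(4d)$. The increments of $S_i=\log h(Y_i)$ are bounded by $\sigma=\log(2d)$.

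Let $D_n$ be the following event: $z=Y_0$ lies in $\Omega_0$, the path $(Y_1,\dots,Y_{n+1})$ is a loop at $z'$ in $\Omega\setminus A(z)$, and $Y_{n+2}=z$. Claim~\ref{C:avoid} gives
\[
\sum_{n<2M}(n+1)\bP(D_n)\ge\frac1{4d}\cdot\frac1{(4d^2)^2}\cdot\frac{\gamma^2b}{64}.
\]
The events $D_n$ are disjoint, because on $D_n$ the first return to $A(Y_0)$ occurs at time $n+2$. If $n\ge j$, then on $D_n$ we have $S_i\le S_0-\gamma/4$ for $1\le i\le j+1$. Lemma~\ref{L:records} with $k=1$ now yields
\[
\sum_{n<2M}(n+1)\bP(D_n)\le\sum_{j<2M}\bP\Big(\bigcup_{n\ge j}D_n\Big)\le\sum_{j<2M}\frac{1+20\sigma/\gamma}{\sqrt{j+1}}\le\frac{C\sqrt N}\gamma .
\]
The last two displays give \eqref{e:goal}.
\end{proof}

When $\gamma_N$ is small we use volume growth instead. Balls in the next lemma are taken in the graph of neighbours.

\begin{lem}\label{L:volume}
For all $N\ge1$ we have $\gamma_N>0$ and
\[
\frac{u_N^2}{u_{2N}}\le\frac4{|B((2d\gamma_N)^{-1/2})|}.
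\]
\end{lem}

\begin{proof}
The vectors $v_x=P^{N/2}\delta_x$ satisfy $\|v_x-v_y\|^2=2(u_N-p_N(x,y))$. Hence
\[
\sum_yp(x,y)\|v_x-v_y\|^2=2\gamma_Nu_N,
\]
and $\|v_x-v_y\|^2\le2d\gamma_Nu_N$ for neighbours. By the triangle inequality,
\[
p_N(o,x)\ge(1-d\gamma_NR^2)u_N\qquad(x\in B(R)).
\]
Since $X$ is infinite, this forces $\gamma_N>0$. Now use $u_{2N}=\sum_xp_N(o,x)^2$.
\end{proof}

\section{Proofs of the Main Results}\label{S:proofs}

\subsection*{Proof of Theorem~\ref{T:general}}
We return to the notation of Sections~\ref{S:prelim}--\ref{S:loops}. Theorems~\ref{T:rec} and~\ref{T:escape} give
\begin{equation}\label{e:boot}
b(r)\le\frac{C\,\omega(r)}{\sqrt{1-r}}\qquad(1/2\le r<1).
\end{equation}
Also
\[
\omega'(r)=\sum_{n\ge1}nr^{n-1}t_n(o,o)\le t(o,o)+4b(r).
\]
Since $\omega\ge1$, it follows that $(\log\omega)'\le C'(1-r)^{-1/2}$. This is integrable, so $\omega$ is bounded. (For groups this is Theorem~\ref{T:Guivarch}, which we have not used.) Thus \eqref{e:boot} becomes $b(r)\le C''(1-r)^{-1/2}$.

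Take $r=1-1/(2n)$, so that $r^{2n}\ge1/4$. As $t_{2j}(x,x)$ is non-increasing in $j$,
\[
\frac{n^2}4\,t_{2n}(x,x)\le\sum_{j=1}^n(2j-1)r^{2j}t_{2j}(x,x)\le b(r)\le C''\sqrt{2n}.
\]
By \eqref{e:inner} and the Cauchy--Schwarz inequality, both $t_{2n}(x,y)$ and $t_{2n+1}(x,y)$ are at most $\sup_zt_{2n}(z,z)$. Since $t_1$ is bounded, the theorem follows.\qed

\subsection*{Proof of Theorem~\ref{T:graphs}}
If $\rho=1$, apply Theorem~\ref{T:growth}. Otherwise take $m(x)=\deg x$ and $p(x,y)=\bP_x(Y_1=y)/\deg y$. With the automorphism group of the graph, these form a cocompact symmetric walk. The norm of $P$ equals $\limsup u_n^{1/n}$, see \cite[\S10]{Woess}. So Theorem~\ref{T:general} applies.\qed

\subsection*{Proof of Corollary~\ref{C:main}}
In each case we check the hypotheses of Theorem~\ref{T:general}.

(1). Take counting measure and $p(x,y)=\mu(x^{-1}y)$. By Kesten's theorem $\rho<1$.

(2). Let $\Delta$ be the modular function, with the convention under which symmetry of $\mu$ reads $\phi(g^{-1})=\Delta(g)\phi(g)$. The function $\Delta^{1/2}\phi$ is invariant under inversion. Its integral is
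\[
c=\int\cosh\big(\tfrac12\log\Delta\big)\,d\mu\ge1,
\]
with strict inequality if $G$ is not unimodular. Let $m$ be left Haar measure and put $p(x,y)=c^{-1}(\Delta^{1/2}\phi)(x^{-1}y)$. Conditions (W1) and (W2) are clear. Condition (W3) holds because $\phi$ has compact support, each $p_j$ is continuous, and the open sets $\{\phi>0\}^j$ cover $G$.

The operator $cP$ is the image of $\mu$ in the right regular representation, so $\rho=\|\lambda_G(\mu)\|/c$. If $G$ is non-amenable, then $\|\lambda_G(\mu)\|<1$ by \cite{BC}. Hence $\rho<1$ in both cases. Finally, $p_n(e,e)=c^{-n}\phi^{*n}(e)$.

(3). Let $m$ be the volume and $p=k_1$, so that $\rho=e^{-\lambda_0}$. The manifold has bounded geometry, so $p$ is bounded and satisfies (W1). The parabolic Harnack inequality \cite{LY} gives $k_1(x,z)\le Ck_2(y,z)$ when $x$ and $y$ are at bounded distance, which is (W3). This proves the bound for integer $t$. For other $t\ge1$, note that $e^{\lambda_0t}k_t(x,x)$ is non-increasing and that $k_t(x,y)^2\le k_t(x,x)k_t(y,y)$.\qed

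\subsection*{Proof of Theorem~\ref{T:first}}
Here $u_n$ again refers to simple random walk, with transition operator $P$. We may assume that $1<\alpha<3/2$.

\begin{clm}\label{C:mid}
$u_{2N}^2/u_{4N}\le C_\alpha N^{-\alpha}$ for all $N\ge1$.
\end{clm}

Apply Section~\ref{S:bridges} to $P^2$, restricted to the vertices that can be reached from $o$ in an even number of steps. The return probabilities of this walk are $u_{2N}$, and its ball of radius $R$ has size comparable to $|B(2R)|$. We use the dichotomy of Theorem~\ref{T:growth}(1).

Suppose first that $|B(R)|\asymp R^D$, so that $D\ge3$. By \eqref{e:aj} and the Cauchy--Schwarz inequality,
\[
\rho_N^N\ge u_{2N}\ge1/|B(N)| .
\]
Hence $\gamma_N=O((\log N)/N)$, and Lemma~\ref{L:volume} gives the claim.

Suppose next that the growth is superpolynomial. Choose $\eps>0$ with $3\eps<3/2-\alpha$. If $\gamma_N\ge N^{-\eps}$, the claim follows from Theorem~\ref{T:finite}. If $\gamma_N<N^{-\eps}$, it follows from Lemma~\ref{L:volume}.

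\begin{clm}\label{C:ratio}
We have $u_{2n+2}/u_{2n}\to\rho^2$. If the graph is not bipartite, then $u_{n+1}/u_n\to\rho$.
\end{clm}

This is well known, and the proof is short. Write $u_n=\int\lambda^n\,d\nu(\lambda)$. By transitivity, the support of $\nu$ is the spectrum of $P$. It lies in $[-\rho,\rho]$ and contains $\rho$, which gives the first limit.

If the graph is not bipartite, choose an odd $\ell$ with $u_\ell>0$. The matrix $P^\ell-u_\ell I$ has non-negative entries. So its norm equals the top of its spectrum, which is $\rho^\ell-u_\ell$. Hence $P^\ell\ge(-\rho^\ell+2u_\ell)I$ as operators, and $-\rho$ is not in the support of $\nu$. The second limit follows.

\medskip

(1). The sequence $u_{2n}$ is log-convex. So for $1\le i\le i'$,
\[
\frac{u_{2i}u_{2i'}}{u_{2i+2i'}}\le\frac{u_{2i}^2}{u_{4i}}\le C_\alpha i^{-\alpha}
\]
by Claim~\ref{C:mid}. This settles the bipartite case.

In the other case put $i=\lfloor j/2\rfloor$ and $i'=\lfloor(n-j)/2\rfloor$. Then $u_j\le u_{2i}$ and $u_{n-j}\le u_{2i'}$. By Claim~\ref{C:ratio} there is $c>0$ with $u_n\ge c\,u_{2i+2i'}$ for all large $n$. This proves (1) for large $n$ and $j\ge2$. The remaining cases are covered by enlarging $C_\alpha$, since the ratio in (1) is a probability.

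\medskip

(2). The passage from (1) to (2) is an instance of the theory of Chover, Ney and Wainger \cite{CNW}. We give a direct argument. Put $a_n=\rho^{-n}u_n$ and $g_n=\rho^{-n}f_n$, with generating functions $A(z)$ and $F(z)$. Then $A=1/(1-F)$, and $A(1)<\infty$ by Theorem~\ref{T:graphs}.

Let $(1-F)^2=\sum_ic_iz^i$. Since $0\le g_n\le a_n$, part (1) gives
\[
|c_i|\le\sum_{j=0}^ia_ja_{i-j}\le Ca_i .
\]
(If $a_i=0$ the middle sum vanishes, because $a_ja_{i-j}\le a_i$.) Comparing coefficients in $F'=(1-F)^2A'$ yields
\[
\frac{f_n}{u_n}=\frac{g_n}{a_n}=\sum_{i=0}^nc_i\Big(1-\frac in\Big)\frac{a_{n-i}}{a_n}.
\]
By part (1), the terms with $i>n/2$ contribute at most $Cn^{-1}\sum_{j=1}^nj^{1-\alpha}$ in absolute value, and this tends to zero. For $i\le n/2$, the $i$-th term is bounded by $C(1+i)^{-\alpha}$. By Claim~\ref{C:ratio} it tends to $c_i$ as $n\to\infty$; in the bipartite case $n$ is even and $c_i=0$ for odd $i$. Dominated convergence gives
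\[
\frac{f_n}{u_n}\longrightarrow\sum_{i\ge0}c_i=(1-F(1))^2=A(1)^{-2},
\]
as required.\qed

\end{document}
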